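# Tight Bounds for Online Edge Coloring in Random Order

Claude

*Autonomous unpublished manuscript*

## Abstract

Bhattacharya, Grandoni and Wajc [SODA'21] showed that an $n$-node graph of maximum degree $\Delta=\omega(\log n)$, whose edges arrive in random order, can be edge colored online with $(1+o(1))\Delta$ colors. The best published bound on the number of colors beyond $\Delta$ is $\tilde O(\Delta^{3/4})$ [Blikstad et al., STOC'24].

Our main result determines this number up to a constant factor. It is $\Theta((\Delta\log n)^{1/3})$ whenever $\log^C n\le\Delta\le n/C$, for an absolute constant $C$.

Our second result shows that the polynomial cost comes from not knowing the vertex degrees. If the graph is regular, or its degrees are given in advance, then $\Delta+\operatorname{polylog} n$ colors suffice. Even then, $\Delta+\Omega(\log\Delta)$ colors are necessary.

Both algorithms are built from one nibble procedure, which uses feedback to keep the vertices missing each color balanced across every cut.

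## 1 Introduction

By Vizing's theorem [19], a simple graph of maximum degree $\Delta$ has a proper edge coloring with $\Delta+1$ colors. In the online problem, edges arrive one at a time and each must receive its final color on arrival. The algorithm is told only $\Delta$ and the number of vertices $n$. The greedy algorithm uses at most $2\Delta-1$ colors. Bar-Noy, Motwani and Naor [4] proved this optimal for small $\Delta$, and conjectured that $(1+o(1))\Delta$ colors suffice when $\Delta=\omega(\log n)$.

**(I) Random-order arrivals.** In this model the graph is arbitrary and the order of its edges is uniformly random. Following [1, 2], Bhattacharya, Grandoni and Wajc [5] proved the conjecture here, with $\Delta+O(\Delta^\gamma\log^{1-\gamma}n)$ colors for a constant $\gamma<1$ close to $1$. Blikstad, Svensson, Vintan and Wajc [6] later proved it for adversarial order, with $\Delta+\tilde O(\Delta^{3/4})$ colors. To our knowledge, theirs is also the best published bound for random order when $\Delta$ is large. Adversarial order requires $\Delta+\Omega(\sqrt\Delta)$ colors [8]. We show that random order requires far fewer extra colors, and find their exact order of growth.

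> **Theorem 1.1.** There are absolute constants $C,c>0$ such that the following hold under random-order arrivals.
>
> (a) An online algorithm uses $\Delta+O((\Delta\log n)^{1/3}+\log^Cn)$ colors w.h.p. on every graph.
>
> (b) If $n$ is large and $\log^7n\le\Delta\le n/C$, then every online algorithm uses more than $\Delta+c(\Delta\log n)^{1/3}$ colors with probability at least $1/2$ on some bipartite graph.

As in [5], the algorithm knows neither the individual degrees nor the number of edges.

**(II) Known degrees.** The algorithms of [1, 2] were designed for regular graphs, and [5] reduces general graphs to nearly regular ones. In our hard instances, all nonzero degrees are within $O((\Delta\log n)^{1/3})$ of $\Delta$. Exactly regular graphs are much easier.

> **Theorem 1.2.** There are absolute constants $C,c>0$ such that the following hold under random-order arrivals.
>
> (a) An online algorithm that is told the degree of every vertex uses $\Delta+O(\log^Cn)$ colors w.h.p. In particular, this many colors suffice for regular graphs.
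>
> (b) If $n$ is large and even and $\log^7n\le\Delta\le n/C$, then every online algorithm uses more than $\Delta+c\log\Delta$ colors with probability at least $1/2$ on some $\Delta$-regular bipartite graph.

The lower bounds are proved in Appendix A.

### 1.1 Our Techniques

**The high-level framework.** We cut the stream into blocks of geometrically decreasing length and give each block its own palette. A palette first colors the few edges left over from the previous block. It is then used up almost completely on its own block, in many small nibbles.

The difficulty is that the vertices missing a color must keep spanning a nearly perfect fractional matching, even when each has only polylogarithmically many neighbors among them. A uniformly random vertex set need not do so: in $K_{\Delta,\Delta}$ its two sides differ by about the square root of its size. Our sets, however, lose vertices in adjacent pairs, so their imbalance across a cut is controlled by the capacity of that cut. We show that such imbalances can be corrected by reweighting edges slightly, and that the weights can be found online.

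**Unknown degrees.** When about $s$ edges per vertex remain, the final degrees are known up to $\pm\sqrt{s\log n}$. We therefore keep at least that many early colors in reserve at each vertex, and spend them as the estimates improve. With $s$ edges per vertex we can spend all but $O(\Delta/s)$ of the colors we intend to spend. The two quantities meet at $(\Delta\log n)^{1/3}$, and the lower bound shows that every algorithm faces this tradeoff.

### 1.2 Further Related Work

Other $(1+o(1))\Delta$ results for random order appear in [10, 14]. Blikstad et al. [7] obtain $(1+o(1))\Delta$ colors in adversarial order already for $\Delta=\omega(\sqrt{\log n})$.

We borrow several ideas. The nibble, and the use of a prefix of the stream to regularize the graph, come from [9, 5]. Random greedy coloring was proposed in [4]. Our reweighting procedure runs Sherman's soft-max descent [18] on Räcke's decomposition [16], which Bansal and Feldheim [3] used for online balancing on a known graph. Lemma D.1 is Karger's cut sampling argument [13]. Approximating a cut from a small sample of its vertices is the idea behind Sapozhenko's containers [17]. The rounding procedure of Lemma B.1 is that of [6], with a random starting set and a threshold that changes over time. Lemma A.1 is a standard switching argument [15].

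## 2 The Basic Algorithm

This section describes how one palette is used up. The analysis is in Appendix C.

**Notation.** We assume that $n$ is large and put $L=\ln n$. The notation $\tilde O$ hides a power of $L$. "W.h.p." means with probability $1-n^{-c}$, for a constant $c$ as large as we wish. For vectors, $x=a\pm b$ is meant coordinatewise.

Graphs are simple, except that they may have *stubs*, which are edges with a single endpoint. A colored stub blocks its color at that endpoint. Every edge has weight $\mu_e=1$, except that we sometimes give stubs smaller weights. We write $F+\kappa$ for $F$ with extra stubs of total weight $\kappa$ at every vertex. For $f\in\mathbb R^F$ and $y\in\mathbb R^V$, let
$$(\partial f)_v=\sum_{e\ni v}\mu_ef_e,\qquad d_F=\partial\mathbf 1,\qquad y(e)=\sum_{v\in e}y_v,\qquad \operatorname{cap}_F(y)=\sum_{e\in F}\mu_e|y(e)|.$$
If every vertex has a stub, we define the *congestion norm*
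$$\|\xi\|_F=\min\{\|f\|_\infty:\partial f=\xi\}=\max_{y\ne0}\frac{\langle y,\xi\rangle}{\operatorname{cap}_F(y)}.$$
The second equality is LP duality. Note that $|\xi_v|\le d_F(v)\|\xi\|_F$.

**Three subroutines.** *Random greedy* gives each arriving edge a uniformly random color among those of the palette not used on adjacent edges.

In a *nibble* with parameter $\delta\le1/100$, each edge arrives with values $x_{e,c}\ge0$ satisfying
$$\sum_{e\ni v}x_{e,c}\le\delta\quad\text{for all }v,c,\qquad\qquad\sum_cx_{e,c}\le1-3\delta\quad\text{for all }e.\tag{1}$$
Each edge $e$ independently proposes at most one color. It proposes $c$ with probability $q_{e,c}=x_{e,c}/\prod_f(1-q_{f,c})$, where $f$ ranges over the earlier adjacent edges. It receives its proposal unless one of these edges made the same proposal. By induction $q_{e,c}\le x_{e,c}/(1-3\delta)$, so this is well defined. Edge $e$ receives $c$ with probability exactly $x_{e,c}$.

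The third subroutine is *steering*, which is constructed in Appendix D.

**Lemma 2.1.** Fix a constant $0<\eta\le1/10$. Suppose that a random-order stream of known length contains the edges of an unknown graph $F$, recognizable on arrival. There is an online algorithm that, given $d\ge L^3$, $\kappa\in[1,d]$ and a target vector $\psi$, assigns each edge of $F$ a value $x'_e\in[0,1+3\eta]$. If all degrees of $F$ lie in $[d/2,2d]$ and $\|\psi-d_F\|_{F+\kappa}\le\eta$, then w.h.p.
$$\|\partial x'-\psi\|_\infty\le\kappa+\tilde O(1).$$

**The input.** Fix a sufficiently small absolute constant $\epsilon>0$. We have $N\le2n$ colors and a parameter $\ell\ge4$. First a graph $J'$ arrives in some fixed order. We are then told a fixed subgraph $J\subseteq J'$, and the number of edges of a graph $F$ that is edge-disjoint from $J'$. Finally $F$ arrives in random order. Put $D=(1-\epsilon/2)N$ and $r=N\mathbf 1-d_J$. The input is *admissible* if

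- **(A1)** $J'$ has maximum degree at most $2\epsilon N$, and all degrees of $F$ are $(1\pm\epsilon^2)D$;
- **(A2)** $\big\|r-\frac{1-\epsilon}{1-\epsilon/2}\,d_F\big\|_{F+L}\le\epsilon^2$;
- **(A3)** $\operatorname{cap}_J(y)\le3\operatorname{cap}_{F+\ell}(y)$ for all $y$.

For large absolute constants $C_1,C_2$, set
$$\delta=L^{-2},\qquad\kappa=\sqrt\ell\,L^{C_1},\qquad\eta=C_2\epsilon^2,\qquad p_i=(1-\epsilon)(1-\delta)^i,$$
$$D_i=(1+\epsilon/4)\,\delta p_iN+N/L^4,\qquad d_i=p_iD_i.$$
We increase each $D_i$ by at most $2$ so that $|F|D_i/D$ is an integer. Let $I$ be the least index with $p_IN\le\kappa L^5$. Then $I\le2L^3$, and $d_i\ge\kappa L$ for $i<I$.

**Phase One.** Color $J'$ by random greedy. Then erase the edges of $J'\setminus J$.

**Phase Two.** For $i=0,\dots,I-1$, round $i$ processes the set $E_i$ of the next $|F|D_i/D$ edges of $F$.

1. Let $H^i_c$ be the set of vertices missing color $c$ at the start of the round. Let $F^i_c$ be the subgraph of $E_i$ induced by $H^i_c$, with its stubs given weight $p_i$.
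2. For each $c$, run steering on $F^i_c$ with parameters $\eta,d_i,\kappa$ and target $d_i\mathbf 1$. Set $x_{e,c}=\delta\mu_ex'_e/(d_i+2\kappa)$ for $e\in F^i_c$, and $x_{e,c}=0$ otherwise. Replace by $0$ any value that would violate (1).
3. At the end of the round, append a *filler* stub for every $c$ and $v\in H^i_c$. Its value for $c$ brings $\sum_{e\ni v}x_{e,c}$ up to exactly $\delta$. Its other values are $0$.
4. Feed the edges and fillers, as they come, to one nibble.

If $I>0$, then $\sum_{i<I}D_i\le(1-3\epsilon/4+o(1))N\le(1-\epsilon/8)D$. So the last $\epsilon/8$ fraction of $F$, which we call its *tail*, is never touched.

**Theorem 2.2.** There is $K=\tilde O(\sqrt\ell)$ such that, on an admissible input, w.h.p. every vertex $v$ has between $r_v-K$ and $r_v$ colored edges in $F$.

## 3 Random-Order Online Algorithms

Let $G$ be the input graph, with $m$ edges and degree vector $d$. We may assume that $\Delta$ exceeds a large power of $L$, since otherwise greedy suffices. Constants in this section may depend on $\epsilon$. If a step below cannot be carried out, the algorithm finishes greedily with fresh colors.

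**Blocks.** Put
$$s_j=2^{-j}\Delta,\qquad u_j=\sqrt{s_jL},\qquad\theta_0=0,\qquad\theta_j=1-(2-\epsilon)2^{-j}\quad(j\ge1).$$
Block $j$ should start after a $\theta_j$ fraction of the stream. Let $d^{(t)}$ be the degree vector of the first $t$ edges. Let $t_0=0$, let $t_1$ be the first time at which $\|d^{(t)}\|_\infty\ge\theta_1\Delta$, and for $j\ge1$ let
$$t_{j+1}=\big\lfloor\theta_{j+1}\Delta\,t_j/\|d^{(t_j)}\|_\infty\big\rfloor.$$

At time $t_1$ we choose a number $\sigma_v$ of stubs to add at each vertex. If the degrees are known, $\sigma_v=\Delta-d_v$. Otherwise
$$\sigma_v=\max\{0,\lfloor\Delta-d_v^{(t_1)}/\theta_1-C_3u_0\rfloor\}$$
for a large constant $C_3$. Call the resulting graph $G^+$ and its degree vector $d^+$. We abbreviate $\|\xi\|=\Delta\|\xi\|_{G^++1}$.

Block $F_j$ consists of the edges in positions $(t_j,t_{j+1}]$ and of $\lfloor\theta_{j+1}\sigma_v\rfloor-\lfloor\theta_j\sigma_v\rfloor$ stubs at each $v$. In $F_0$ the stubs come last. In later blocks we shuffle them uniformly among the real edges. Thus, for $j\ge1$, the length of $F_j$ is known at its start, and its order is uniform given its edge set and the past. The vector $P_j=d^{(t_j)}+\theta_j\sigma$ is also known at that point.

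**Lemma 3.1.** W.h.p. $\Delta-O(u_0)\le d^+_v\le\Delta$ for all $v$. Moreover, for all $j\ge1$ with $s_j\ge L^2$ and all $y$,
$$\|P_j-\theta_jd^+\|=O(u_j),\qquad\operatorname{cap}_{F_{j-1}}(y)=(1\pm o(1))(\theta_j-\theta_{j-1})\operatorname{cap}_{G^+}(y)\pm2\|y\|_1.$$

The lemmas of this section are proved in Appendix B. On the event of Lemma 3.1 we have $\|\xi\|_\infty\le2\|\xi\|$. We always have $\|d^+\|\le\Delta$.

**Palettes.** For $j=1,\dots,j^*$ we run the basic algorithm with a new palette of $N_j$ colors and $F=F_j$. At the start of $F_j$ we will know a vector $T_j$. It is the planned number of edges at each vertex that palettes $1,\dots,j$ have colored when this run ends. Put $T_0=0$ and $r_j=\lfloor T_j-P_j\rfloor$. The graph $J'$ of run $j$ consists, in order, of:

1. *reserve* stubs, used only in Section 3.2, of which $\mathrm{res}_j(v)$ at vertex $v$ are kept in $J$ and the others are erased;
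2. the edges of $F_{j-1}$ that no earlier palette colors, as they arrive;
3. *padding* stubs, which bring $d_J$ up to exactly $N_j\mathbf 1-r_j$.

The edges that run $j^*$ leaves uncolored, and all later edges, are colored greedily with fresh colors. By Lemma 3.1 they form a graph of maximum degree $O(s_{j^*})$. So the total number of colors is
$$\sum_{j\le j^*}N_j+O(s_{j^*}).\tag{2}$$

In Section 3.2 some edges in the tail of $F_j$ receive reserved colors. Let $\mathrm{rec}_j$ be their degree vector. If run $j-1$ met the conclusion of Theorem 2.2, or if $j=1$, then the edges in item 2 have degree vector $P_j-T_{j-1}-\mathrm{rec}_{j-1}\pm(K+2)$. The numbers of padding stubs needed are therefore
$$N_j\mathbf 1-(T_j-T_{j-1})+\mathrm{rec}_{j-1}-\mathrm{res}_j\pm(K+3).\tag{3}$$

**Lemma 3.2.** On the event of Lemma 3.1, the input of run $j$ is admissible provided that:

- $s_j\ge L^3$ and $N_j=(1+o(1))s_j$;
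- $\|T_j-(1-2^{-j})d^+\|\le\epsilon^3s_j$;
- the padding numbers are nonnegative, and each vertex has at most $\ell$ reserve and padding stubs, of which $o(s_j)$ are reserve stubs.

The input of run $j$ does not depend on the coins used in that run. We may therefore condition on $J'$, $J$ and the edge set of $F_j$ when applying Theorem 2.2.

### 3.1 Warm-up: Known Degrees

*Proof of Theorem 1.2(a).* Here $d^+=\Delta\mathbf 1$, and we use no reserve. We may assume $K\ge4$. Since $K=\tilde O(\sqrt\ell)$, we can choose $\ell=L^{O(1)}$ with $\ell\ge4K$. Let
$$T_j=(1-2^{-j})\Delta\mathbf 1,\qquad N_j=\lceil s_j+2K\rceil,$$
and let $j^*$ be the last index with $s_j\ge\ell L^3$. The padding numbers (3) lie in $[0,4K]$. By induction, Lemma 3.2 and Theorem 2.2 apply w.h.p. to every run. By (2), we use $\Delta+O(\ell L^3)$ colors. ∎

### 3.2 General Graphs

Let $k=(\Delta L)^{1/3}$, so that $u_0=k^{3/2}$. Let $A$ be a large constant. Constants in $O(\cdot)$ do not depend on $A$. Define
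$$b=\lfloor\log_2k\rfloor,\qquad a=\lfloor3b/8\rfloor,\qquad h_j=Au_b\,2^{0.8(b-j)},\qquad\rho_j=h_j/\Delta\qquad(a\le j\le b).$$
Palettes $1,\dots,a$ create the reserve, and blocks $a+1,\dots,b$ spend it. At least about $h_j$ reserved colors should remain at each vertex after block $j$. The definitions give
$$Au_0\le h_a\le2Au_0=o(s_b),\qquad h_j\ge Au_j,\qquad h_b=\Theta(Ak),\qquad2^{-a}u_a=O(k^{15/16}).\tag{4}$$

At the start of block $j$ we estimate $d^+$ by $\hat d_j=P_j/\theta_j$. By Lemma 3.1, $\|\hat d_j-d^+\|=O(u_j)$. Put
$$\beta=1-2^{-a},\qquad g_a=(1-\rho_a)\hat d_1,\qquad g_j=(1-\rho_j)\hat d_j\quad(a<j\le b),\qquad\pi=\mathbf 1-g_a/\Delta.$$
Since $\hat d_1=\Delta\pm O(u_0)$, we have $\pi_v=(1\pm O(1/A))\rho_a$.

**Creating the reserve.** For $j\le a$, run $j$ starts with an independent $\mathrm{Bin}(N_j,2\rho_a)$ number of reserve stubs at each vertex $v$. Each is later kept in $J$ independently with probability $\pi_v/(2\rho_a)$. A color is *reserved at $v$* if a kept reserve stub at $v$ holds it.

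These stubs come first, so at each vertex they receive uniformly random distinct colors. Hence, given the stream, each color of the first $a$ palettes is reserved at each $v$ independently with probability $\pi_v$. No other edge at $v$ receives that color from the basic algorithm, so it is still free for a real edge.

**Spending the reserve.** We use the following guarantee.

**Lemma 3.3.** Edges in the tails of $F_{a+1},\dots,F_b$ can be properly colored online, each with a color reserved at all its endpoints, so that w.h.p.
$$\mathrm{rec}_j=\beta(g_j-g_{j-1})\pm O(2^j)\pm\tilde O(k^{3/4})\qquad(a<j\le b).$$

*Proof of Theorem 1.1(a).* Let $\ell=u_0L$, so that $K=\tilde O(k^{3/4})$. Let $j^*$ be the last index with $s_j\ge A^2k$. Set
$$N_j=\big\lceil s_j+k^{19/20}+A2^j\,\mathbb 1[j\le b+1]\big\rceil,\qquad
T_j=\begin{cases}(1-2^{-j})g_a,&j\le a,\\[2pt] \beta g_{\min(j-1,b)}+\sum_{a<i\le j}2^{-i}\hat d_i,&j>a.\end{cases}$$
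We check the hypotheses of Lemma 3.2 by induction on $j$. Clearly $N_j=(1+o(1))s_j$. By (4), the norm $\|T_j-(1-2^{-j})d^+\|$ is $O(Au_0)$ for $j\le b$ and $O(Ak)$ for $j>b$. In both cases it is at most $\epsilon^3s_j$.

For $j\le a$, a Chernoff bound gives
$$\mathrm{res}_j=N_j\pi\pm\tilde O(k^{3/4})=s_j\mathbf 1-2^{-j}g_a\pm\tilde O(k^{3/4}).$$
So the padding numbers (3) are $N_j-s_j\pm\tilde O(k^{3/4})$.

For $j>a$, Lemma 3.3 shows that they are
$$N_j\mathbf 1-2^{-j}\hat d_j\pm O(2^j)\,\mathbb 1[j\le b+1]\pm\tilde O(k^{3/4}).$$
By (4), each entry of $2^{-j}\hat d_j$ lies between $s_j-O(u_0)$ and $s_j+O(k^{15/16})$.

In both cases the padding numbers lie in $[0,O(u_0)]$. Reserve stubs occur only for $j\le a$, and w.h.p. there are $O(Au_0)=o(s_j)$ of them per vertex. Thus every run is admissible w.h.p. By (2), the number of colors is at most
$$\Delta+O(Lk^{19/20})+A2^{b+2}+O(A^2k)=\Delta+O(A^2k).\qquad∎$$

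## 4 Conclusions and Open Questions

**Small degrees.** Our bounds match only for $\Delta\ge\log^Cn$, and we have not optimized $C$. Is the number of extra colors $\Theta((\Delta\log n)^{1/3})$ all the way down to $\Delta=\Theta(\sqrt{\log n})$? At that point the expression becomes $\Theta(\Delta)$, in agreement with [5, 7].

**Regular graphs.** Theorem 1.2 leaves the power of the logarithm open. Do $\Delta+O(\log n)$ colors suffice?

**Unknown $\Delta$.** We use $\Delta$ to predict the end of the stream. We do not know whether Theorem 1.1(a) holds without this knowledge.

# Appendix

## A Lower Bounds for Random-Order Arrivals

Both proofs use a uniformly random simple bipartite graph $M$ with prescribed degrees. It has $n_0\ge36\Delta$ left vertices, with degrees in $[\Delta,2\Delta]$. Its right degrees are $\Delta-1$ or $\Delta$.

By Yao's principle we may fix a deterministic algorithm. We give it a fixed palette and let it leave an edge uncolored where it would need a further color. It *succeeds* if it colors every edge. Below, $\gamma>0$ is a small constant on which $O(\cdot)$ does not depend.

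Time runs backwards: at *time $s$*, a fraction $s/\Delta$ of the edges is still to come, up to rounding. A history is *good* at time $s$ if every vertex of $M$ has between $s/2$ and $3s$ edges to come. Let $\mathcal G$ be the event that this holds at all times $s\ge L^2$. It occurs w.h.p.

**Lemma A.1.** Given a good history at time $s$, a fixed pair $uw$ is a future edge of $M$ with probability at most $36s/n_0$. It is the next edge with probability at most $72/n_0^2$.

*Proof.* The set $R$ of future edges is uniform among the bipartite graphs that have the required degrees and avoid the past edges. Also $|R|\ge n_0s/2$. If $uw\in R$, then at least $n_0s/2-9\Delta s\ge n_0s/4$ edges $u'w'\in R$ satisfy $uw',u'w\notin M$. Replacing $uw,u'w'$ by $uw',u'w$ gives another possible $R$, and each one arises in at most $9s^2$ ways. This proves the first bound. The next edge is uniform in $R$, which proves the second. ∎

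The input $G$ is either $M$, or $M$ with each left vertex split in two by random labels that reveal nothing about the future of $M$. In both cases $G$ has at least as many left as right vertices. Let $n_0x_c(s)$ be the number of left vertices of $G$ missing color $c$ at time $s$. At most this many right vertices miss $c$. Put $\phi_c=1/(x_c+1/n_0)$.

**Lemma A.2.** For $s\ge s'\ge L^2$, given any history at time $s$, we have $\mathbb E[(\phi_c(s')-\phi_c(s))\mathbb 1_{\mathcal G}]=O(s)$.

*Proof.* Suppose that the history is good and $X\ge1$ left vertices miss $c$. By Lemma A.1, the next edge can receive $c$ with probability at most $72X^2/n_0^2$. If it does, $\phi_c$ grows by $n_0/(X(X+1))$. The expected growth per step is therefore at most $72/n_0$, and $O(n_0s)$ steps remain. ∎

### A.1 Proof of Theorem 1.1(b)

Let $k=(\Delta L)^{1/3}$, $q=\lfloor\gamma k\rfloor$, $s=\Delta/k$ and $n_0=\lfloor n/4\rfloor$. Then $q\ge L^2$, $qs\le\gamma\Delta$, and $\sqrt{sL}=k=o(s)$.

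Give the left vertices of $M$ degree $2\Delta-q$, and use $\lceil n_0(2\Delta-q)/\Delta\rceil$ right vertices. Split each left vertex into two twins. A fair coin makes one twin *heavy*. It receives a uniformly random set of $\Delta$ of the edges, and the other twin receives the remaining $\Delta-q$. This graph is $G$; we ignore the isolated vertices that pad it to $n$ vertices. The palette has $\Delta+\lfloor q/100\rfloor$ colors.

The left side of $G$ exceeds the right side by at least $n_0q/(2\Delta)$ vertices. Since color classes are matchings, at all times
$$x_c\ge q/(2\Delta).\tag{5}$$

**Many colors must be nearly used up early.** Call $c$ *dead* if $x_c(s)\le18q/\Delta$. If the algorithm succeeds, counting colored edges gives $\sum_cx_c(q)\le4q$. Then at least $\Delta/2$ colors have $x_c(q)\le8q/\Delta$, and hence $\phi_c(q)\ge\Delta/(9q)$. Such a color is dead unless $\phi_c(q)-\phi_c(s)\ge\Delta/(18q)$. By Lemma A.2, the expected number of colors for which this happens together with $\mathcal G$ is $O(qs)=O(\gamma\Delta)$. So the probability of succeeding with fewer than $\Delta/4$ dead colors is $O(\gamma)$.

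**Some heavy vertex misses many dead colors.** Fix a good history at time $s$ with at least $\Delta/4$ dead colors. We may also assume that every twin has current degree $\Delta-s\pm O(k)$, since this holds w.h.p.

By (5), at least $n_0q/8$ pairs consist of a twin and a dead color that it misses. Twins missing fewer than $q/32$ dead colors account for at most $n_0q/16$ of these pairs. Hence at least $n_0q/(32\Delta)\ge n^{1/4}$ twins miss $q/32$ or more dead colors. Call them *exposed*.

The sequences of twin labels at the left vertices of $M$, read in order of arrival, are independent of each other and of the ordered graph $M$. Given the history, the coins are therefore independent of each other and of the future of $M$. If two twins have current degrees $\alpha$ and $\alpha'$, Bayes' rule shows that the odds of the first being heavy are
$$\prod_{i=0}^{q-1}\frac{\Delta-\alpha'-i}{\Delta-\alpha-i}=\exp(\pm O(qk/s))=n^{\pm O(\gamma)}.$$
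For small $\gamma$, some exposed twin is thus heavy with probability $1-o(1)$. Let $v$ be the first one. This choice is independent of the future of $M$.

To receive a dead color $c$, the vertex $v$ needs a future edge to one of the at most $18n_0q/\Delta$ right vertices missing $c$. By Lemma A.1 this has probability $O(qs/\Delta)=O(\gamma)$. So, except with probability $O(\gamma)$, the vertex $v$ ends up missing at least $q/64$ colors. Its degree is $\Delta$, so the algorithm fails. The total probability of success is $O(\gamma)<1/2$. ∎

### A.2 Proof of Theorem 1.2(b)

Let $G=M$ be $\Delta$-regular with $n_0=n/2$. The palette has $\Delta+q$ colors, where $q\le L$. On success, $\sum_cx_c(s)=s+q$ at all times. Put $s'=L^2$, and call $c$ *rare at time $s$* if $x_c(s)\le\gamma/s$. For $s'\le s\le\Delta/L$, each of the following fails with probability $O(\gamma)$.

1. The colors rare at time $s$ keep at least half of their total $x_c$ until the end. Indeed, by Lemma A.1, each of them loses in expectation at most a $36sx_c(s)\le36\gamma$ fraction.
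2. At least half of the colors not rare at time $s$ have $x_c(s')\ge\gamma/(3s)$. Indeed, by Lemma A.2, each of them has $\phi_c(s')\le2s/\gamma$ except with probability $O(\gamma)$.

By Markov's inequality, except with probability $O(\gamma)$, statement 1 holds at $s'$ and both statements hold for at least half of the powers of two $s\in[L^5,\Delta/L]$. Suppose that this happens and the algorithm succeeds.

For each such $s$, the rare colors have total $x_c(s)$ at most $2q$. Since $x_c\le1$, at least $s/2$ colors are not rare. So at least $s/4$ colors have $x_c(s')\ge\gamma/(3s)$. At most $(s'+q)s'/\gamma\le s/8$ colors are not rare at time $s'$.

For any $x>0$, the numbers $\gamma/(3s)$ that are at most $x$, with $s$ a power of two, sum to at most $2x$. Summing over the $\Omega(\log\Delta)$ values of $s$ above gives
$$2q\ \ge\sum_{c\text{ rare at }s'}x_c(s')\ \ge\ \frac12\sum_s\frac\gamma{3s}\cdot\frac s8\ =\ \Omega(\gamma\log\Delta).$$
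For smaller $q$, the probability of success is therefore $O(\gamma)<1/2$. ∎

## B Deferred Proofs from Section 3

*Proof of Lemma 3.1.* Let $G'$ be $G$ with stubs of total weight $1+\max\{0,\Delta/2-d_v\}$ at each $v$. Apply Lemma D.1 to $G$ and $G'$, for every interval of the stream. W.h.p., each interval $S$ covering a fraction $\tau$ of the stream satisfies
$$\Delta\|d_S-\tau d\|_{G'}=O(\sqrt{\tau\Delta L}+L).\tag{6}$$
The same bound follows for $\|d_S-\tau d\|_\infty$. Hence $t_1/m=\theta_1\pm O(u_0/\Delta)$ and $d^{(t_1)}/\theta_1=d\pm O(u_0)$. This gives the bounds on $d^+$, and these imply $\operatorname{cap}_{G'}\le\operatorname{cap}_{G^++1}$.

Suppose that $t_j/m\ge\epsilon/4$ and $0\le1-t_j/m\le2^{2-j}$. Applying (6) to the edges after $t_j$ gives $\|d^{(t_j)}-(t_j/m)d\|=O(u_j)$. In particular, $\|d^{(t_j)}\|_\infty=\Delta t_j/m\pm O(u_j)$. Therefore $t_{j+1}/m=\theta_{j+1}\pm O(u_j/\Delta)$, and the supposition holds for $j+1$. The constants do not grow with $j$. Since $\|d\|\le\Delta$,
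$$\|P_j-\theta_jd^+\|=\|d^{(t_j)}-\theta_jd\|=O(u_j).$$
The real edges of $F_{j-1}$ form a $(1\pm o(1))(\theta_j-\theta_{j-1})$ fraction of the stream, and the block has $(\theta_j-\theta_{j-1})\sigma_v\pm1$ stubs at $v$. The last assertion now follows from the capacity estimate of Lemma D.1. ∎

*Proof of Lemma 3.2.* Apart from rounding errors of at most $1$ per coordinate:

- $r_j$ differs from $(1-\epsilon)2^{-j}d^+$ by a vector of norm at most $\epsilon^3s_j+O(u_j)$;
- $d_{F_j}$ differs from $(1-\epsilon/2)2^{-j}d^+$ by a vector of norm $O(u_j)=o(s_j)$.

Reading these estimates coordinatewise gives (A1). By Lemma 3.1, $\operatorname{cap}_{F_j+L}\ge2^{-j-1}\operatorname{cap}_{G^++1}$, so $\|\xi\|_{F_j+L}\le2\|\xi\|/s_j$. The rounding errors have $\|\cdot\|_{F_j+L}$-norm $O(1/L)$. Hence the left side of (A2) is at most $2\epsilon^3+o(1)$. Finally, Lemma 3.1 gives
$$\operatorname{cap}_J(y)\le\operatorname{cap}_{F_{j-1}}(y)+\ell\|y\|_1\le(2+o(1))\operatorname{cap}_{F_j}(y)+(\ell+7)\|y\|_1,$$
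which implies (A3). ∎

For Lemma 3.3 we need to round a fractional matching whose values change scale over time. The *load* of a vertex is the sum of the values of its edges.

**Lemma B.1.** Let a graph arrive in a fixed order, divided into phases, with fixed values $x_e\ge0$. Let $\pi\in(0,1]^V$. Let $\rho_j\le1$ be decreasing, and let $\omega_j\le1/100$ satisfy $\omega_{j+1}\rho_{j+1}^2\ge1.1\,\omega_j\rho_j^2$. Suppose that for every phase $j$:

- each edge of the phase has $x_e\le\omega_j\rho_j^2$;
- each vertex has load at most $\rho_j$ within the phase;
- each vertex $v$ has total load at most $\pi_v-\rho_j/2$ at the end of the phase.

Let $W$ contain each $v$ independently with probability $\pi_v$. Given $W$, one can build a matching inside $W$ online so that each edge of phase $j$ is chosen with probability between $(1-O(\omega_j))x_e$ and $x_e$. The probability includes the choice of $W$.

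*Proof.* Start with $w_v=\mathbb 1[v\in W]/\pi_v$. When $e$ arrives in phase $j$, skip it if an endpoint has $w_v>4/\rho_j$. Otherwise choose it with probability
$$p_e=x_e\prod_{v\in e}w_v\le16\omega_j.$$
If $e$ is chosen, set $w_v=0$ at its endpoints. If not, divide these weights by $1-p_e$. The chosen edges form a matching inside $W$, and $w_v\le8/\rho_j$ through phase $j$.

Consider a product of the weights of at most four distinct vertices, each stopped at a fixed time no later than the end of phase $i$. Its initial expectation is $1$. A step preserves its conditional expectation, unless the arriving edge joins two of these vertices before either is stopped. Such a step multiplies the conditional expectation by a factor in $[1,1+32\omega_i]$, and there are at most six such steps. So the product has expectation $1+O(\omega_i)$.

Fix $e$ in phase $j$, and let $U=\prod_{v\in e}w_v$ just before $e$ arrives. The graph is simple, so this product is a martingale until then, and $\mathbb EU=1$. Thus
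$$\Pr[e\text{ chosen}]=x_e\big(1-\mathbb E[U\,\mathbb 1(e\text{ skipped})]\big).$$

Fix $v\in e$. For an earlier edge $f$ at $v$, let $w_f$ be the weight of its other endpoint just before $f$ arrives, with $w_f=1$ for a stub. If $w_v>0$ and $f$ is neither skipped nor chosen, then $f$ decreases $1/w_v$ by exactly $x_fw_f$. So if $U>0$, then just before $e$,
$$\frac1{w_v}\ge\pi_v-\sum_fx_fw_f\ge\frac{\rho_j}2-\sum_{i\le j}Z_i,\qquad\text{where }Z_i=\sum_{f\text{ in phase }i}x_f(w_f-1).$$
In that case $v$ causes a skip only if $\sum_iZ_i>\rho_j/4$.

To bound $\mathbb E[UZ_i^2]$, we may stop the martingale $U$ at the end of phase $i$ when $i<j$. For distinct $f,f'$ in phase $i$, expanding into products of weights gives $\mathbb E[U(w_f-1)(w_{f'}-1)]=O(\omega_i)$. Since $(w_f-1)^2\le1+8w_f/\rho_i$, we also have $\mathbb E[U(w_f-1)^2]=O(1/\rho_i)$. Now $\sum x_f\le\rho_i$ and $\sum x_f^2\le\omega_i\rho_i^3$, so
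$$\mathbb E[UZ_i^2]=O(\omega_i\rho_i^2).$$
These bounds grow geometrically with $i$. Minkowski's inequality, under the probability measure with density $U$, gives $\mathbb E[U(\sum_iZ_i)^2]=O(\omega_j\rho_j^2)$. By Chebyshev's inequality, $\mathbb E[U\,\mathbb 1(e\text{ skipped})]=O(\omega_j)$. ∎

*Proof of Lemma 3.3.* **Fractional values.** Fix $a<j\le b$. Let $F'$ be the tail of $F_j$, and put $d'=\frac\epsilon8(1-\frac\epsilon2)s_j$. Apply Lemma D.1 inside $F_j$ and combine it with Lemma 3.1. W.h.p. the degrees of $F'$ are $(1\pm o(1))d'$, and
$$\operatorname{cap}_{F'+L}\ge\frac{d'}{2\Delta}\operatorname{cap}_{G^++1},\qquad\Big\|d_{F'}-\frac{d'}\Delta d^+\Big\|_{F'+L}=o(1).$$
Let $\bar h=h_{j-1}-h_j\in[0.7h_j,0.75h_j]$. By (4),
$$\|g_j-g_{j-1}-(\bar h/\Delta)d^+\|=O(h_j/A).$$
So the target $\psi=(d'/\bar h)(g_j-g_{j-1})$ satisfies $\|\psi-d_{F'}\|_{F'+L}=O(1/A)\le1/10$. Run steering on $F'$ with this target, $\eta=1/10$ and $\kappa=L$. Set $x_e=\bar hx'_e/(d'\Delta)$.

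W.h.p. the loads in this block are $(g_j-g_{j-1}\pm\tilde O(1))/\Delta$, which is at most $\rho_j$. The total load of $v$ so far is
$$\frac{g_j(v)-g_a(v)\pm\tilde O(1)}{\Delta}\le\pi_v-\frac{\rho_j}2,$$
because $g_j(v)\le\Delta-h_j+O(u_j)$. Also $x_e\le\omega_j\rho_j^2$, where $\omega_j=C_42^j/h_j$ for a constant $C_4$ independent of $A$. We have $\omega_j=O(1/A)$, and $\omega_j\rho_j^2$ grows by the factor $2^{0.2}>1.1$ per block. Lemma B.1 therefore applies, with the tails as its phases.

**Rounding.** Condition on the ordered blocks, which determine $x$ and $\pi$. The first $a$ palettes have $\beta\Delta+O(k)\le\Delta$ colors in total. For each of them, run Lemma B.1 independently, with $W$ the set of vertices at which the color is reserved. An edge chosen by at least one color receives one such color. This coloring is proper.

The number of colors choosing an edge at $v$ in block $j$ has mean at most $h_j$, and this mean equals
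$$\beta(g_j-g_{j-1})(v)\pm O(h_j\omega_j)\pm\tilde O(1).$$
Here $h_j\omega_j=O(2^j)$. By a Chernoff bound, the deviation from the mean is $O(\sqrt{h_jL})=\tilde O(k^{3/4})$ w.h.p.

It remains to subtract the repeated choices of an edge. Reveal the colors one at a time. While at most $2h_j$ edges at $v$ in this block have been chosen, the next color chooses one of them with probability at most $2h_j\omega_j\rho_j^2$. W.h.p. the number of repetitions is therefore $O(h_j^2/s_j+L)$. Since $h_j^2/s_j\le h_a^2/s_a=\tilde O(k^{3/8})$, the lemma follows. ∎

## C Analysis of the Basic Algorithm (Proof of Theorem 2.2)

In this appendix, constants in $O(\cdot)$ do not depend on $\epsilon$, and the powers of $L$ hidden in $\tilde O(\cdot)$ do not depend on $C_1$. We assume $I>0$, since otherwise $N=\tilde O(\kappa)$ and the theorem is trivial.

### C.1 Concentration for the two coloring subroutines

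For a random partial coloring, let $X_{e,c}$ indicate that $e$ has color $c$. Call the coloring *concentrated* if the following holds. Let $t\ge1$, and let $\Psi$ be any function with
$$|\Psi(X)-\Psi(X')|\le\sum_{e,c}\lambda_{e,c}|X_{e,c}-X'_{e,c}|,\qquad0\le\lambda_{e,c}\le\Lambda.$$
Then, with probability at least $1-2e^{-t}$,
$$|\Psi-\mathbb E\Psi|=O\Big(\sqrt{\Lambda t\textstyle\sum_{e,c}\lambda_{e,c}\,\mathbb EX_{e,c}}+\Lambda t\Big).\tag{7}$$

**Lemma C.1.** A nibble with fixed values is concentrated. Two nonadjacent vertices both receive a given color with probability at most $2\delta^2$.

*Proof.* Reveal the proposals in order. If $f$ proposes $c$ instead of nothing, this affects only $X_{f,c}$ and the variables $X_{e,c}$ of later adjacent edges that propose $c$. So the conditional mean of $\Psi$ changes by at most
$$B_{f,c}=\lambda_{f,c}+\sum_{e\sim f}q_{e,c}\lambda_{e,c}\le2\Lambda.$$
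The Doob martingale has increments $O(\Lambda)$, and its total conditional variance is at most $\sum q_{f,c}B_{f,c}^2=O(\Lambda\sum\lambda_{e,c}x_{e,c})$. Freedman's inequality gives (7).

For the second claim, the two vertices have disjoint edge sets. Each sees a proposal of $c$ with probability at most $\delta/(1-3\delta)$. ∎

**Lemma C.2.** Random greedy with $N$ colors, on a graph of maximum degree at most $2\epsilon N\le N/20$, is concentrated and has $\mathbb EX_{e,c}=1/N$. Two nonadjacent vertices both receive a given color with probability $O(\epsilon^2)$.

*Proof.* The marginals follow from the symmetry of the colors. At least $0.9N$ colors are always available, so two given edges both receive $c$ with probability at most $2/N^2$. This proves the last claim.

Fix the colors of the edges before $f$. Compare the runs in which $f$ receives $c_1$ and $c_2$, coupling each later choice optimally. Suppose that $i$ neighbors of a later edge $e$ differ between the runs. Then $e$ differs with probability at most $2i/N$. It has color $c$ in exactly one run with probability at most $2/N$. The latter bound improves to $2i/N^2$ unless some neighbor has color $c$ in exactly one run.

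Let $\alpha_e$ be the probability that $e$ differs, and $\alpha^c_e$ the probability that it has color $c$ in exactly one run. Let $M$ be $2/N$ times the adjacency matrix of the line graph. It is symmetric, with row sums at most $1/5$. We have shown that
$$\alpha\le\mathbf 1_f+M\alpha,\qquad\alpha^c\le\mathbb 1[c\in\{c_1,c_2\}]\,\mathbf 1_f+M\alpha^c+M\alpha/N.$$
With $\Gamma=(\sum_{i\ge0}M^i)^2$, this gives $\alpha^c\le(\mathbb 1[c\in\{c_1,c_2\}]+1/N)\,\Gamma\mathbf 1_f$.

Put $B_{f,c}=\sum_e\Gamma_{fe}\lambda_{e,c}$. The row sums of $\Gamma$ are at most $2$, so $B_{f,c}\le2\Lambda$ and $\sum B_{f,c}\le2\sum\lambda_{e,c}$. The conditional means of $\Psi$ in the two runs differ by at most
$$B_{f,c_1}+B_{f,c_2}+\frac1N\sum_cB_{f,c}\le6\Lambda.$$
Edge $f$ takes each color with probability at most $2/N$. So its step of the Doob martingale has conditional variance $O(\Lambda\sum_cB_{f,c}/N)$. Freedman's inequality gives (7). ∎

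### C.2 Counting estimates

Apply Lemma D.1 to $F$ and $F+1$. W.h.p., for all $i<I$ and all $y$,
$$\Big|\operatorname{cap}_{E_i}(y)-\frac{D_i}D\operatorname{cap}_F(y)\Big|+\Big|\Big\langle y,\,d_{E_i}-\frac{D_i}Dd_F\Big\rangle\Big|\le o(1)\,\frac{D_i}D\operatorname{cap}_{F+1}(y).\tag{8}$$
In particular, the degrees of $E_i$ are $(1\pm O(\epsilon^2))D_i$.

In Sections C.2 and C.3 we fix an ordering of $F$ that satisfies (8), and take probabilities over the algorithm's coins. The values $x_{e,c}$ of a round are then determined at its start, so Lemma C.1 applies to the round conditionally on the past.

**Claim C.3.** Fix $j\le I$, $\Lambda>0$, $t\ge L^2$, and a family of pairs $(S,c)$ with nonnegative weights of total $W$. Suppose that all the sets $S$ are single vertices ($\nu=1$), or all are two-ended edges of $E_j$ ($\nu=2$). Call $(S,c)$ *alive at $i$* if $S\subseteq H^i_c$, and let $\Psi_i$ be the total weight alive at $i$.

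Except with probability $\tilde O(e^{-t})$, the following implication holds. Suppose that for all $v$ and $c$, the pairs $(S,c)$ with $v\in S$ have total weight at most $\Lambda$, and for each $i<j$ those alive at $i$ have total weight at most $\Lambda p_i^{\nu-1}$. Then
$$\Psi_j=(1\pm O(\epsilon^2))\,p_j^\nu W\pm\tilde O(\Lambda p_j^{\nu-1}t).$$

*Proof.* By (A1) and (A2), $\Pr[v\in H^0_c]=r_v/N=(1\pm O(\epsilon^2))p_0$. By inclusion–exclusion and Lemma C.2, each pair is alive at $0$ with probability $(1\pm O(\epsilon^2))p_0^\nu$.

In (7), take $\lambda_{e,c}$ to be the total weight of the pairs $(S,c)$ with $S$ meeting $e$. Then $\lambda_{e,c}\le2\Lambda$ and $\sum\lambda_{e,c}\mathbb EX_{e,c}\le2W$. Hence $\Psi_0=(1\pm O(\epsilon^2))p_0^\nu W\pm\tilde O(\Lambda t)$.

Because of the fillers, each $v\in H^i_c$ receives $c$ in round $i$ with probability exactly $\delta$. By Lemma C.1, a living pair survives the round with probability $(1\pm O(\delta^2))(1-\delta)^\nu$. Applying (7) as before, now to the living pairs, gives
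$$\Psi_{i+1}/p_{i+1}^\nu=(1\pm O(\delta^2))\,\Psi_i/p_i^\nu\pm\tilde O(\Lambda t/p_i).$$
The claim follows because $I\delta^2=o(1)$. ∎

Taking $t=L^2$ and a union bound, we obtain the following w.h.p.

- **(E1)** For $i\le I$, each vertex lies in $H^i_c$ for $(1\pm O(\epsilon^2))p_iN$ colors $c$. Here we use $\nu=1$ and $\Lambda=1$.
- **(E2)** Each two-ended edge of $E_i$ lies inside $H^i_c$ for at most $(1+O(\epsilon^2))p_i^2N+\tilde O(1)$ colors $c$. Here we use $\nu=2$ and $\Lambda=1/p_i$.
- **(E3)** For $i\le j<I$, each vertex has at most $2p_iD_j$ of its $E_j$-neighbors in $H^i_c$. All degrees of $F^i_c$ are $(1\pm O(\epsilon^2))d_i$. Here we apply the case $\nu=1$, $\Lambda=1$ to neighborhoods, and recall that stubs have weight $p_i$.

### C.3 The missing colors stay balanced

Call round $i$ *clean* if no value is replaced by $0$ and every filler has value at most $4\delta\kappa/d_i$.

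**Claim C.4.** W.h.p. the following holds for all $i<I$ and all $c$. If the rounds before $i$ are clean, then $\|d_{F^i_c}-d_i\mathbf 1\|_{F^i_c+\kappa}\le\eta$.

*Proof.* We work on the event (E3). Fix $c$ and drop it from the notation. Extend vectors on $H^i$ by zero, and let $\xi=d_{F^i}-d_i\mathbf 1_{H^i}$.

**A fixed test vector.** Fix $z\in\{0,\pm1\}^V$ and $t\ge\max\{L^2,\|z\|_1/N\}$. Put $Q=\operatorname{cap}_F(z)/D$. The estimates in this step fail with probability $\tilde O(e^{-t})$.

Apply Claim C.3 to the positive and the negative parts of $\mu_ez(e)$, for $e\in E_i$. For two-ended edges use $\nu=2$ and $\Lambda=4D_i$, which (E3) permits. For stubs use $\nu=1$ and $\Lambda=2d_i$. Together with (8), this gives
$$\operatorname{cap}_{F^i}(z)=(1\pm O(\epsilon^2))\,p_id_iQ\pm\tilde O(d_it),\tag{9}$$
$$\langle z,d_{F^i}\rangle=p_id_i\big(\langle z,d_F\rangle/D\pm O(\epsilon^2)Q\big)\pm\tilde O(d_it).\tag{10}$$
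Since $D_i\ge N/L^4$, the same claim gives $\sum_{v\in H^i}|z_v|=\tilde O(d_it)$. All three estimates also hold for each earlier round.

Next consider $Z_j=\langle z,\mathbf 1_{H^j}\rangle/p_j$. We have $p_0Z_0=\langle z,\mathbf 1\rangle-\sum_{e\in J}z(e)X_{e,c}$. By (A2),
$$\mathbb EZ_0=\frac{\langle z,r\rangle}{p_0N}=\frac{\langle z,d_F\rangle}D\pm O(\epsilon^2)Q\pm\tilde O(t).$$
By (A3), $\operatorname{cap}_J(z)/N\le3Q+3\ell t$. So (7) gives $|Z_0-\mathbb EZ_0|=O(\sqrt{Qt}+\sqrt\ell\,t)$.

In a round $j<i$, the values at every vertex of $H^j$ sum to exactly $\delta$. Therefore
$$p_{j+1}(Z_{j+1}-Z_j)=-\sum_ez(e)(X_{e,c}-x_{e,c}),$$
where the sum includes the fillers. If the round is clean, then
$$\sum_e|z(e)|x_{e,c}\le\frac{2\delta}{d_j}\operatorname{cap}_{F^j}(z)+\frac{4\delta\kappa}{d_j}\sum_{v\in H^j}|z_v|\le p_jQ+\tilde O(\kappa t).$$
By (7), $|Z_{j+1}-Z_j|\le O(\sqrt{Qt/p_j})+\tilde O(\sqrt\kappa\,t/p_j)$. Summing over at most $2L^3$ rounds and using the AM–GM inequality,
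$$Z_i=\langle z,d_F\rangle/D\pm O(\epsilon^2)Q\pm\tilde O\big((\sqrt\ell+\sqrt\kappa)\,t/p_i\big).$$
Subtract $p_id_iZ_i$ from (10), and bound $Q$ using (9). We obtain
$$|\langle z,\xi\rangle|\le O(\epsilon^2)\operatorname{cap}_{F^i}(z)+\tilde O\big((\sqrt\ell+\sqrt\kappa)\,d_it\big).\tag{11}$$

**A small family of test vectors.** For $s\in\{0,\pm1\}^V$, let $z(s)_v$ be the element of $\{0,\pm1\}$ nearest to $-L^{-2}\sum_{u:\,uv\in E_i}s_u$, with ties resolved toward $0$. This vector does not depend on the coins, and $\|z(s)\|_1\le2N\|s\|_1$. At most $(2n)^j$ vectors $s$ have $\|s\|_1=j$. Hence, w.h.p., (11) holds for every $z(s)$ with $t=L^2\|s\|_1$. The case $s=0$ is trivial.

**All test vectors.** Let $y\in\{0,\pm1\}^V$ be supported on $H^i$. Keep each coordinate of $y$ independently with probability $L^2/d_i$, and set the others to zero. By the Markov and Bernstein inequalities and (E3), some outcome $s$ satisfies $\|s\|_1\le2L^2\|y\|_1/d_i$ and
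$$L^{-2}\sum_{u:\,uv\in E_i}s_u=d_i^{-1}\sum_{u:\,uv\in E_i}y_u\pm0.1\qquad\text{for all }v\in H^i.$$
Let $z=z(s)$. Its parameter $t$ satisfies $d_it\le2L^4\|y\|_1$.

Suppose that $v\in H^i$ has $\sum_{e\ni v}\mu_e|y(e)|\le d_i/10$ in $F^i$. Then
$$\Big|d_{F^i}(v)\,y_v+\sum_{u:\,uv\in E_i}y_u\Big|\le d_i/10,$$
and so $z_v=y_v$. Thus $y$ and $z$ differ on at most $20\operatorname{cap}_{F^i}(y)/d_i$ vertices of $H^i$. By (E3), it follows that
$$\operatorname{cap}_{F^i}(z)=O(\operatorname{cap}_{F^i}(y)),\qquad|\langle y-z,\xi\rangle|\le O(\epsilon^2)\operatorname{cap}_{F^i}(y).$$
Now (11) yields
$$|\langle y,\xi\rangle|\le O(\epsilon^2)\operatorname{cap}_{F^i}(y)+\tilde O(\sqrt\ell+\sqrt\kappa)\,\|y\|_1.$$
So far we have used $\eta$ only through $\eta\le1/10$. We can therefore choose $C_2$ so that the first coefficient is at most $\eta$, and $C_1$ so that the second is at most $\eta\kappa$. It suffices to test the norm on sign vectors (Appendix D), so the claim follows. ∎

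### C.4 Wrapping up the proof of Theorem 2.2

Given the earlier rounds and the set $E_i$, the graphs $F^i_c$ are determined and the order of $E_i$ is uniform. So, w.h.p., every call to steering whose hypotheses hold has error at most $2\kappa$. Intersect this event with those of Sections C.2 and C.3. We show by induction that all rounds are clean.

If the rounds before $i$ are clean, then (E3) and Claim C.4 supply the hypotheses of Lemma 2.1. So the values for color $c$ at each $v\in H^i_c$ sum to between $\delta(1-4\kappa/d_i)$ and $\delta$. By (E2) for two-ended edges and (E1) for stubs,
$$\sum_cx_{e,c}\le\big((1+O(\epsilon^2))p_i^2N+\tilde O(1)\big)\frac{(1+3\eta)\delta}{d_i}\le\frac{1+O(\epsilon^2)}{1+\epsilon/4}+o(1)\le1-3\delta.$$
Thus no value is replaced, and round $i$ is clean.

By (E1), the conditional expected number of fillers colored at $v$ in a clean round is at most $2p_iN\cdot4\delta\kappa/d_i=\tilde O(\kappa)$. By (7), their actual number is $\tilde O(\kappa)$ w.h.p. After the last round, $v$ misses at most $2p_IN=\tilde O(\kappa)$ colors. All the other colors among the $r_v$ that $v$ missed after Phase One have gone to edges of $F$. Since $\kappa=\sqrt\ell\,L^{C_1}$, the theorem follows. ∎

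## D Useful Tools, and the Proof of Lemma 2.1

We use three published results.

- **Concentration [11, 12].** A martingale with increments at most $B$ in absolute value and total conditional variance at most $\sigma^2$ deviates from its start by $O(\sigma\sqrt t+Bt)$, with probability at least $1-2e^{-t}$. The same bound holds for the deviation from its mean of the sum of a sample without replacement. There $B$ bounds the terms, and $\sigma^2$ is the expected sum of their squares.
- **Cut counting [13].** A capacitated graph on $n$ vertices with minimum cut at least $\lambda>0$ has $n^{O(i)}$ cuts of capacity at most $i\lambda$, for every $i\ge1$.
- **Räcke's decomposition [16].** A connected graph on $n$ vertices, with capacities within a polynomial factor of each other, has a family of $O(n)$ cuts with the following property. Every demand vector of total zero that overloads none of these cuts can be routed with congestion $\log^{O(1)}n$.

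**Sign vectors.** For $\theta>0$ let $y^\theta_v=\operatorname{sgn}(y_v)\,\mathbb 1[|y_v|>\theta]$. Then $y=\int_0^\infty y^\theta d\theta$, and $|y(e)|=\int_0^\infty|y^\theta(e)|\,d\theta$ for every edge. So a linear inequality between capacities and inner products holds for all $y$ once it holds on $\{0,\pm1\}^V$.

**The double cover.** Given $F$, form a network with vertices $v^+,v^-$ for $v\in V$, and a root. An edge $uv$ becomes the two edges $u^+v^-$ and $v^+u^-$. A stub at $v$ becomes two edges joining $v^+$ and $v^-$ to the root. Capacities equal weights. For a sign vector $y$, the cut around $\{v^+:y_v=1\}\cup\{v^-:y_v=-1\}$ has capacity $\operatorname{cap}_F(y)$.

Moreover, $\|\xi\|_F$ is the least congestion of a flow with supply $\xi_v$ at $v^+$ and $-\xi_v$ at $v^-$. In one direction, send $\mu_ef_e$ along both copies of $e$. In the other, average the flows on the two copies. Using one row for each cut of Räcke's family, we obtain a matrix $R$ with $O(n)$ rows such that
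$$\|R\xi\|_\infty\le\|\xi\|_F\le\tilde O(1)\,\|R\xi\|_\infty\qquad\text{for all }\xi.\tag{12}$$

**Lemma D.1.** Let $F'$ arise from $F$ by adding stubs. Suppose that every vertex of $F'$ has degree at least $d$ and stub weight at least $1$. Let a random-order stream contain the edges of $F$, and let $S$ consist of those in a fixed interval covering a fraction $\tau$ of the stream. Then w.h.p., for all $y$,
$$|\operatorname{cap}_S(y)-\tau\operatorname{cap}_F(y)|+|\langle y,d_S-\tau d_F\rangle|\le O\Big(\frac{\sqrt{\tau dL}+L}d\Big)\operatorname{cap}_{F'}(y).$$

*Proof.* Let $U$ be a nonempty set of non-root vertices in the double cover of $F'$. If $|U|\ge d/2$, its edges to the root have capacity at least $d/2$. Otherwise any one vertex of $U$ has capacity at least $d/2$ leaving $U$. So the minimum cut is at least $d/2$, and $n^{O(i)}$ sign vectors have $\operatorname{cap}_{F'}(y)\le id$.

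For a fixed sign vector, both deviations are $O(\sqrt{\tau\operatorname{cap}_F(y)\,t}+t)$, except with probability $4e^{-t}$. Take $t=C'L\operatorname{cap}_{F'}(y)/d$ for a large constant $C'$, and apply a union bound. ∎

*Proof of Lemma 2.1.* In this proof, $\operatorname{cap}$ and $\|\cdot\|$ refer to $F+\kappa$. Divide the stream into $T=\lfloor d/L^2\rfloor$ intervals, covering fractions $\tau_i\in[1/(2T),2/T]$. Let $S_i$ be the edges of $F$ in interval $i$, and let $S_i^+=S_i+\tau_i\kappa$. By Lemma D.1, w.h.p. for all $i$,
$$\operatorname{cap}_{S_i^+}=(1\pm o(1))\,\tau_i\operatorname{cap},\qquad\|d_{S_i}-\tau_i\psi\|\le(\eta+o(1))\,\tau_i.\tag{13}$$
The rest of the proof is deterministic.

Give the edges of $S_1$ the value $0$. Apply (12) to $S_1^+$ and rescale. This gives the algorithm a matrix $R$ with $\|R\xi\|_\infty\le\|\xi\|\le\alpha\|R\xi\|_\infty$, where $\alpha=\tilde O(1)$. Let
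$$\gamma=\frac{\eta T}{2\alpha},\qquad\Phi(\xi)=\ln\sum_j2\cosh\big(\gamma(R\xi)_j\big).$$
The function $\Phi$ is convex, $\Phi(0)=O(L)$, and $\Phi(\xi)\ge\gamma\|\xi\|/\alpha$. Its second derivative in a direction $\zeta$ is at most $\gamma^2\|R\zeta\|_\infty^2$.

The algorithm keeps an error vector $\xi$, initially $0$. At the start of interval $i\ge2$ it computes $y=\nabla\Phi(\xi)$. It gives each $e\in S_i$ the value
$$x'_e=1-3\eta\operatorname{sgn}y(e).$$
At the end of the interval it adds to $\xi$ the vector
$$\zeta=d_{S_i}-\tau_i\psi-3\eta\,\partial f,\qquad\text{where }f_e=\operatorname{sgn}y(e)\text{ for }e\in S_i^+.$$
By (13), $\|\zeta\|\le\tau_i$ and $\langle y,\zeta\rangle\le-\eta\tau_i\operatorname{cap}(y)$. Hence
$$\Phi(\xi+\zeta)-\Phi(\xi)\le-\eta\tau_i\operatorname{cap}(y)+\gamma^2\tau_i^2/2.\tag{14}$$
Since $\gamma\tau_i\le\eta/\alpha$, this increase is always at most $1$. If $\Phi(\xi)\ge2\Phi(0)$, convexity gives
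$$\operatorname{cap}(y)\,\|\xi\|\ge\langle y,\xi\rangle\ge\Phi(\xi)-\Phi(0)\ge\frac{\gamma\|\xi\|}{2\alpha}.$$
Then $\operatorname{cap}(y)\ge\gamma/(2\alpha)$, and the right side of (14) is at most $0$. So $\Phi\le2\Phi(0)+1$ throughout. At the end, $\|\xi\|=\tilde O(1/T)$ and $\|\xi\|_\infty\le3d\|\xi\|=\tilde O(1)$.

The true error $\partial x'-\psi$ differs from $\xi$ in two ways. The first interval contributes $\tau_1\|\psi\|_\infty=O(L^2)$ per vertex. The extra stubs of the graphs $S_i^+$ contribute at most $3\eta\kappa$. Thus $\|\partial x'-\psi\|_\infty\le\kappa+\tilde O(1)$. ∎

## References

1. G. Aggarwal, R. Motwani, D. Shah, A. Zhu. Switch scheduling via randomized edge coloring. FOCS 2003.
2. B. Bahmani, A. Mehta, R. Motwani. Online graph edge-coloring in the random-order arrival model. *Theory of Computing* 8, 2012.
3. N. Bansal, O. Feldheim. The power of two choices in graphical allocation. STOC 2022. arXiv:2106.06051.
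4. A. Bar-Noy, R. Motwani, J. Naor. The greedy algorithm is optimal for on-line edge coloring. *Information Processing Letters* 44, 1992.
5. S. Bhattacharya, F. Grandoni, D. Wajc. Online edge coloring algorithms via the nibble method. SODA 2021. arXiv:2010.16376.
6. J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Online edge coloring is (nearly) as easy as offline. STOC 2024. arXiv:2402.18339.
7. J. Blikstad, O. Svensson, R. Vintan, D. Wajc. Online edge coloring: sharp thresholds. FOCS 2025. arXiv:2507.21560.
8. I. R. Cohen, B. Peng, D. Wajc. Tight bounds for online edge coloring. FOCS 2019. arXiv:1904.09222.
9. D. Dubhashi, D. Grable, A. Panconesi. Near-optimal, distributed edge colouring via the nibble method. *Theoretical Computer Science* 203, 1998.
10. A. Dudeja, R. Goswami, M. Saks. Randomized greedy online edge coloring succeeds for dense and randomly-ordered graphs. SODA 2025. arXiv:2406.13000.
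11. D. Freedman. On tail probabilities for martingales. *Annals of Probability* 3, 1975.
12. W. Hoeffding. Probability inequalities for sums of bounded random variables. *Journal of the American Statistical Association* 58, 1963.
13. D. Karger. Random sampling in cut, flow, and network design problems. *Mathematics of Operations Research* 24, 1999.
14. J. Kulkarni, Y. P. Liu, A. Sah, M. Sawhney, J. Tarnawski. Online edge coloring via tree recurrences and correlation decay. STOC 2022. arXiv:2111.00721.
15. B. McKay. Subgraphs of random graphs with specified degrees. *Congressus Numerantium* 33, 1981.
16. H. Räcke. Minimizing congestion in general networks. FOCS 2002.
17. A. Sapozhenko. On the number of connected subsets with given cardinality of the boundary in bipartite graphs. *Metody Diskretnogo Analiza* 45, 1987.
18. J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013. arXiv:1304.2077.
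19. V. G. Vizing. On an estimate of the chromatic class of a p-graph. *Diskretnyi Analiz* 3, 1964.
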